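\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf The optimal Nekhoroshev exponent\\ of a generic indefinite twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
The actions of an analytic nearly-integrable Hamiltonian system with $n$ degrees of freedom are generically stable for a time $\exp(\eps^{-a})$. Under convexity, the best exponent $a$ is known and has order $1/n$. We determine the best exponent for almost every indefinite quadratic integrable part: on a ball around its critical point, it equals $1/(n(n-1))$, for every $n\ge2$. The exponent is asymptotic to $n^{-2}$ in every region where the energy surfaces have curvatures of both signs. These Hamiltonians are not steep. We also prove that an elliptic equilibrium with no resonance of order at most four is exponentially stable as soon as its twist matrix belongs to a set of full measure, whatever the higher resonances and the higher order terms. For remainders of order six, we determine the optimal uniform exponent, which is $2/(n(n-1))$. The main new ingredient is a fractional moment estimate on the frequency displacement that a resonance can produce.

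\section{Introduction}

\subsection{Long time stability of nearly-integrable systems}

Consider a real-analytic Hamiltonian in action-angle variables
$$
H(I,\theta)=h(I)+f(I,\theta),\qquad (I,\theta)\in\R^n\times\T^n,\qquad |f|\le\eps .
$$
Nekhoroshev \cite{N77} proved that, if $h$ is \emph{steep}, there are $a,b>0$ such that all solutions satisfy
\begin{equation}\label{nek}
|I(t)-I(0)|\le\eps^b\qquad\text{for }|t|\le\exp(\eps^{-a})
\end{equation}
when $\eps$ is small. The best value of $a$ fixes the time scale on which instability can appear, and finding it is a central problem of the theory.

For quasi-convex $h$ the problem is well understood. Lochak and Neishtadt \cite{LN} and P\"oschel \cite{P} obtained the exponent $1/(2n)$. Bounemoura and Marco \cite{BM} improved it, and Zhang and Zhang \cite{ZZ} reached any exponent below $1/(2(n-2))$, which matches the known examples of Arnol'd diffusion. See also \cite{YL1}.

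\subsection{Generic stability without convexity}

Convexity is not generic, and it fails in important problems of Celestial Mechanics. Steepness is generic \cite{N73}. Barbieri \cite{Ba} gave a modern proof of this fact, together with explicit criteria. Two difficulties remain. First, the generic condition involves the derivatives of $h$ up to an order close to $n^2/4$. Near an elliptic equilibrium, this calls for a Birkhoff normal form of very high order \cite{BFN1,BFN2}. Secondly, the resulting exponents, which involve a product of steepness indices \cite{GCB}, are only lower bounds. They do not say how stable a generic non-convex system really is.

The basic non-convex model is
\begin{equation}\label{quad}
h(I)=\alpha\cdot I+\tfrac12QI\cdot I,\qquad \omega(I):=\nabla h(I)=\alpha+QI,
\end{equation}
where the symmetric matrix $Q$, called the \emph{twist}, is indefinite. It is the leading part of the normal form at an equilibrium or at an invariant torus. Some of its energy surfaces contain straight lines, so it is not steep. Nevertheless, exponential stability holds if $Q$ is non-degenerate on rational subspaces in a Diophantine sense. This idea is due to Morbidelli and Guzzo \cite{MG}, and it was developed in \cite{GLF,Ni07,BN}. Almost every $Q$ satisfies such a condition \cite{Bo}. The numerical experiments of Guzzo, Lega and Froeschl\'e \cite{GLF} indicate that diffusion is then very slow, but faster than in the convex case.

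Recently, Yu and Li \cite{YL2} obtained sharp exponents of order $1/n$ for indefinite Hessians, after removing a set of initial actions of volume $O(\sqrt\eps)$. For the stability of \emph{all} solutions, to our knowledge, neither the optimal exponent nor its order in $n$ was known.

\subsection{The exponent of a generic twist}

We shall prove refined versions of the following two statements.

\begin{thm}\label{intro1}
Let $n\ge2$ and $h(I)=\frac12QI\cdot I$ on a ball centered at the origin. For almost every indefinite $Q$, estimate \eqref{nek} holds for every $a<\frac1{n(n-1)}$, with some $b>0$. For every $a>\frac1{n(n-1)}$ and every small $\eps$, some analytic perturbation of size $\eps$ produces a drift of order one within the time $\exp(\eps^{-a})$.
\end{thm}

Thus the loss of convexity changes the order of the exponent from $n^{-1}$ to $n^{-2}$.

\begin{thm}\label{intro2}
There is a set of twist matrices of full measure with the following property. An analytic elliptic equilibrium with no resonance of order at most four, and whose twist belongs to this set, is exponentially stable.
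\end{thm}

For a definite twist, this is the theorem of Fass\`o, Guzzo and Benettin \cite{FGB} and Niederman \cite{Ni98}. Theorem \ref{intro2} shows that the normal form of order four is almost always enough in the indefinite case too.

\subsection{Informal presentation of the proofs}

There are about $K^{n(n-1)}$ hyperplanes spanned by integer vectors of length at most $K$. A generic indefinite $Q$ is therefore degenerate, up to an error $K^{-n(n-1)}$, on one of them. Once this error is below $\eps$, the perturbation can cancel it. This opens a channel of the kind found by Nekhoroshev \cite{N77} (see also \cite{Ni06}), along which the actions drift at speed $e^{-CK}$.

The difficult part is to show that nothing faster can happen. As in \cite{N77,P}, we attach to an orbit a chain of resonances of increasing multiplicity, weighted by covolumes. Each link of the chain amplifies the displacement of the frequency by a factor, which we call its \emph{gain}. A Diophantine bound on each gain separately loses too much. Using the conservation of energy, we show that the product of all the gains along a flag has finite moments of every order below two. A whole chain thus costs no more than its worst possible link. The use of fractional moments is borrowed from localization theory \cite{AMo}.

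To reach the exact exponent, we treat separately the orbits that are far from all resonances of low order, by averaging twice as in \cite{ZZ}. Along the other orbits a short resonant vector is always present, and this reduces the number of chains to be counted.

\subsection{Structure of the work}

Section \ref{not} fixes the notations and Section \ref{res} states the results. Section \ref{gain} studies the gains, and Section \ref{guided} contains the geometry of resonances. Theorems A, B and C are proved in Sections \ref{pA}, \ref{pB} and \ref{pC}. The normal form is proved in the Appendix.

\section{Main notations and definitions}\label{not}

Throughout, $n\ge2$, $\T=\R/2\pi\Z$ and
$$
N:=n(n-1)/2 .
$$
Norms are Euclidean, and $\osc$ denotes the diameter of the range of a function. The letters $C,c$ denote positive constants which may depend on the fixed data, but never on $\eps$, $K$, the perturbation or the solution.

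For a subspace $\Gamma\subset\R^n$, let $\pi_\Gamma$ be the orthogonal projection onto $\Gamma$, and set $Q_\Gamma:=\pi_\Gamma Q|_\Gamma$. For $K\ge1$, a \emph{$K$-subspace} is a subspace spanned by integer vectors of norm at most $K$; we include $\{0\}$. A \emph{$K$-flag} is a complete flag of $K$-subspaces. We write $|\Gamma|$ for the covolume of $\Gamma\cap\Z^n$, with $|\{0\}|=1$. A $K$-subspace satisfies $1\le|\Gamma|\le K^{\dim\Gamma}$. The covolume of a rational hyperplane is the norm of its primitive normal vector.

Two elementary facts will be used. Let $\Gamma$ be a $K$-subspace of dimension $m$. The Voronoi cells of $\Gamma\cap\Z^n$ have diameter at most $mK$, so that
\begin{equation}\label{count}
\#\{k\in\Gamma\cap\Z^n:\ |k|\le K\}\le CK^m/|\Gamma| .
\end{equation}
Next, let $k\in\Z^n\setminus\Gamma$ and $\Lambda=\Gamma+\R k$. Then $|\Lambda|\le|\Gamma|\dist(k,\Gamma)\le|\Gamma||k|$. Decomposing $k$ along $\Gamma$ and $\Gamma^\perp$, we obtain
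\begin{equation}\label{add}
|\Lambda|\,|\pi_\Lambda w|\le|\Gamma|\,\big(|k\cdot w|+2|k|\,|\pi_\Gamma w|\big)\qquad\text{for all }w\in\R^n .
\end{equation}

\section{Main results}\label{res}

We denote by $\cQ_n$ the set of invertible symmetric matrices that satisfy the conclusions of Propositions \ref{dioph} and \ref{null}. It has full Lebesgue measure.

\subsection{The optimal exponent}

Fix an open ball $\cB\subset\R^n$ and $s\in(0,1]$, and let $h$ be given by \eqref{quad}. For a real-analytic $f$, we write $\|f\|\le\eps$ if $f$ is holomorphic and bounded by $\eps$ on
$$
\{I\in\mathbb C^n:\dist(I,\cB)<s\}\times\{\theta:\max_j|\operatorname{Im}\theta_j|<s\}.
$$

\begin{defn}
The \emph{stability time} $T(\eps,\rho)$ is the infimum of the numbers $T>0$ for which there are $f$ with $\|f\|\le\eps$ and a solution of $h+f$ such that $I([0,T])\subset\cB$ and $|I(T)-I(0)|\ge\rho$.
\end{defn}

\begin{thm*}[\bf A]
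Let $Q\in\cQ_n$, and let $a,b>0$ satisfy $n(n-1)a+2b<1$. There is $\eps_0=\eps_0(Q,\cB,s,a,b)>0$ such that
$$
T(\eps,\eps^b)\ge\exp(\eps^{-a})\qquad\text{whenever }0<\eps\le\eps_0\text{ and }|\alpha|\le\eps^{-2}.
$$
\end{thm*}

\begin{thm*}[\bf B]
Let $Q\in\cQ_n$ be indefinite, and fix $\alpha\in\R^n$. Suppose that some $I_*\in\cB$, with frequency $\omega_*=\omega(I_*)$, satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $Q^{-1}\omega_*\cdot\omega_*=0$; in this case set $m=n$;
\item[(ii)] $\omega_*\ne0$ and the form $Q$ takes both signs on $\omega_*^\perp$; in this case set $m=n-1$.
\end{enumerate}
Then there is $\rho_0>0$ such that, for every $a>\frac1{m(m-1)}$ and all small $\eps$,
$$
T(\eps,\rho_0)\le\exp(\eps^{-a}).
$$
\end{thm*}

In case (i), which includes every ball containing the critical point of $h$, the two theorems give
$$
\lim_{\eps\to0}\frac{\log\log T(\eps,\rho)}{\log(1/\eps)}=\frac1{n(n-1)}\qquad\text{for all }0<\rho\le\rho_0 .
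$$
In case (ii), the lower and upper limits lie between $\frac1{n(n-1)}$ and $\frac1{(n-1)(n-2)}$. Hence the order $n^{-2}$ is not a feature of one special energy level.

\subsection{Elliptic equilibria}

For $z=(x,y)\in\R^{2n}$, set $I_j=(x_j^2+y_j^2)/2$ and consider
\begin{equation}\label{ell}
H(z)=\alpha\cdot I+\tfrac12QI\cdot I+F(z),\qquad C_0^{-1}\le|\alpha|\le C_0 .
\end{equation}
Here $F$ is real-analytic, and it is holomorphic with $|F(z)|\le C_0|z|^d$ on the complex ball $|z|<s$. By Birkhoff's theorem, an analytic elliptic equilibrium with no resonance of order less than $d$ takes this form, for $d\in\{5,6\}$.

\begin{thm*}[\bf C]
Let $Q\in\cQ_n$ and $d\in\{5,6\}$.
\begin{enumerate}
\item[(i)] Let $a,b>0$ satisfy $n(n-1)a+2b<d-4$. There is $\varrho_0=\varrho_0(Q,C_0,s,a,b)>0$ such that, for $\varrho\le\varrho_0$, every solution of \eqref{ell} with $|z(0)|\le\varrho$ satisfies
$$
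|I(t)-I(0)|\le\varrho^{2+b}\qquad\text{for }|t|\le\exp(\varrho^{-a}).
$$
\item[(ii)] Let $Q$ be indefinite, $d=6$ and $a>\frac2{n(n-1)}$. For every small $\varrho$ there are a Hamiltonian \eqref{ell}, with $C_0=s=1$, and a solution with $|z(0)|\le\varrho$, such that $|I(t)-I(0)|\ge\varrho^2/(16n)$ at some time $0<t\le\exp(\varrho^{-a})$.
\end{enumerate}
\end{thm*}

\begin{rmk}
Invariant tori are covered by Theorem A. If $H=\alpha\cdot I+\frac12QI\cdot I+O(|I|^3)$ is analytic near $\{0\}\times\T^n$, the rescaling $I\mapsto\varrho I$ gives $\eps=C\varrho$. For $Q\in\cQ_n$, solutions starting at distance $\varrho$ from the torus thus stay at distance at most $2\varrho$ for a time $\exp(\varrho^{-a})$. This holds for every $a<\frac1{n(n-1)}$ and every frequency $\alpha$.
\end{rmk}

\begin{rmk}
Optimality is meant in the usual uniform sense: the perturbation depends on $\eps$ in Theorem B, and $\alpha,F$ depend on $\varrho$ in Theorem C(ii). We do not determine the exact exponent in case (ii) of Theorem B. We also do not settle the case of a generic non-quadratic $h$ on a fixed domain, where the Hessian varies with $I$. We conjecture that the order $n^{-2}$ is the correct generic lower bound there as well.
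\end{rmk}

\section{The gain of a resonance and its properties}\label{gain}

In a resonance $\Gamma$, the actions move parallel to $\Gamma$, the projection of the frequency on $\Gamma$ is small, and the energy is almost constant. The following quantity measures how far the frequency can move under these three constraints.

\begin{defn}\label{defgain}
Let $\Gamma\subset\Lambda$ be subspaces of $\R^n$. The \emph{gain} $G(\Gamma,\Lambda)$ is the least $G\in[1,\infty]$ with the following property. If $\delta>0$ and $x$ is a continuous curve in an affine subspace parallel to $\Gamma$, with
$$
|\pi_\Gamma Qx|\le\delta,\qquad \osc(Qx\cdot x)\le\delta^2,
$$
then $\osc(\pi_\Lambda Qx)\le G\delta$.
\end{defn}

The gain increases with $\Lambda$, and $G(\{0\},\Lambda)=1$. Let $\mathbf e_1,\dots,\mathbf e_n$ be the canonical basis. Looking at each coordinate of $Qx$, we get for $\Gamma\neq\R^n$
\begin{equation}\label{coord}
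G(\Gamma,\R^n)\le C\max_{\mathbf e_i\notin\Gamma}G(\Gamma,\Gamma+\R\mathbf e_i).
\end{equation}

\subsection{An explicit bound}

Let $\Gamma$ be a hyperplane of $\Lambda$, with unit normal $e\in\Lambda$, and let $m=\dim\Lambda\ge2$. Set $B=Q_\Lambda^{-1}$, and choose an orthonormal basis of $\Lambda$ in which $B$ is diagonal, with eigenvalues $|\beta_1|>\dots>|\beta_m|$. Write $e=(e_1,e')$ in this basis, let $B'=\operatorname{diag}(\beta_2,\dots,\beta_m)$, and put
$$
q=Be\cdot e,\qquad p=B'e'\cdot e'=q-\beta_1e_1^2,\qquad \gamma=|B'e'| .
$$
We define $\cG=\cG(\Gamma,\Lambda)\ge1$ by
\begin{equation}\label{major}
\cG^2=1+\frac{|\beta_2|}{|q|}+\frac1{|e_1|}\left(\frac\gamma{|p|}+\frac\gamma{|q|}+\sqrt{\frac{|\beta_2|}{|p|}}\right).
\end{equation}
We set $\cG=\infty$ if $Q_\Lambda$ is singular, if two eigenvalues have the same modulus, or if a denominator vanishes. For fixed $\Gamma,\Lambda$, this happens only on a null set of matrices $Q$.

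\begin{lemma}\label{explicit}
One has $G(\Gamma,\Lambda)\le C\,\cG(\Gamma,\Lambda)$, where $C$ depends only on $\|Q\|$.
\end{lemma}

\begin{proof}
Assume $\cG<\infty$ and let $x$ be as in Definition \ref{defgain}. Write
$$
\xi:=\pi_\Lambda Qx=\lambda e+\zeta,\qquad \zeta\in\Gamma,\quad|\zeta|\le\delta .
$$
It suffices to prove that $\ell:=\delta^{-1}\osc\lambda\le C\cG$. We shall use that $(\osc u)^2\le4\osc(u^2)$ for any real continuous function $u$ on an interval.

\emph{Step 1.} Decompose $x$ along $\Lambda$ and its $Q$-orthogonal complement. The first component is $B\xi$ and the second is constant. Hence $Be\cdot\xi$ is a constant $c_1$, and
$$
\osc(B\xi\cdot\xi)\le\delta^2\le\|Q\|\,|\beta_2|\,\delta^2 .
$$
Subtracting $(c_1/q)e$ from $\xi$ does not change $\zeta$, and it changes $\lambda$ and $B\xi\cdot\xi$ by constants. We may therefore assume that $Be\cdot\xi=0$.

\emph{Step 2.} Now $B\xi\cdot\xi=-q\lambda^2+B\zeta\cdot\zeta$. Since $\beta_1e_1^2=q-p$, this gives
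\begin{equation}\label{first}
\ell^2\le C\frac{|\beta_1|}{|q|}\le C\,\frac{|p|+|q|}{e_1^2\,|q|}.
\end{equation}

\emph{Step 3.} Write $\zeta=(\zeta_1,\zeta')$ and set $\mu=B'e'\cdot\zeta'$, so that $|\mu|\le\gamma\delta$. The relation $Be\cdot\xi=0$ reads $\beta_1e_1\xi_1=-(p\lambda+\mu)$. Eliminating $\xi_1$, we find
$$
B\xi\cdot\xi=\frac{q\,(p\lambda^2+2\lambda\mu)+\mu^2}{q-p}+B'\zeta'\cdot\zeta' .
$$
Therefore $\osc(p\lambda^2+2\lambda\mu)\le C\delta^2(\gamma^2+|q-p||\beta_2|)/|q|$. Since $p\lambda^2+2\lambda\mu=p(\lambda+\mu/p)^2-\mu^2/p$, we obtain
\begin{equation}\label{second}
\ell^2\le C\left(\frac{\gamma^2}{p^2}+\frac{\gamma^2}{|pq|}+\frac{|\beta_2|}{|p|}+\frac{|\beta_2|}{|q|}\right).
\end{equation}

\emph{Step 4.} If $|p|\le|q|$, then \eqref{first} gives $\ell\le C/|e_1|$ and \eqref{second} gives $\ell\le C(\gamma/|p|+|\beta_2/p|^{1/2})$. The product of these two bounds is at most $C\cG^2$.

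If $|q|\le|p|$, then \eqref{second} shows that either $\ell^2\le C|\beta_2/q|$ or $\ell\le C\gamma|pq|^{-1/2}$. In the second case we multiply by the bound $\ell\le C|p/q|^{1/2}/|e_1|$ from \eqref{first}, and get $\ell^2\le C\gamma/|e_1q|$.
\end{proof}

\subsection{Fractional moments}

The point of the next lemma is that its constant does not depend on $B$, however degenerate $Q_\Lambda$ may be.

\begin{lemma}\label{moment}
Let $1/2<\nu<1$. If $B$ is fixed as above and $e$ is uniformly distributed on the unit sphere of $\Lambda$, then $\mathbb E\,\cG^{2\nu}\le C(m,\nu)$.
\end{lemma}

\begin{proof}
Each non-constant term in \eqref{major} is homogeneous of degree $-2$ in $e$. It is therefore enough to bound the integral of its $\nu$-th power over the cube $[-1,1]^m$. Uniformly in $c\in\R$, and for $0<\nu'<1/2$, we have
\begin{equation}\label{ints}
\int_{-1}^1\frac{du}{|u^2+c|^{\nu'}}\le C,\qquad
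\int_{-1}^1\Big|\frac u{u^2+c}\Big|^\nu du\le C,\qquad
\int_\R\frac{du}{|u^2+c|^{\nu}}\le\frac C{|c|^{\nu-1/2}} .
\end{equation}
The first bound follows from the Cauchy--Schwarz inequality applied to the two complex linear factors, the second from partial fractions, and the third from scaling.

For the term $|\beta_2/q|$, we integrate in $e_1$ with the third bound, using $|\beta_1/\beta_2|\ge1$. We then integrate in $e_2$ with the first bound and $\nu'=\nu-1/2$.

For the other terms we fix $e_1$. Since $\gamma\le\sum_{j\ge2}|\beta_je_j|$, the second bound in each variable $e_j$ controls the integrals of $(\gamma/|p|)^\nu$ and $(\gamma/|q|)^\nu$. The first bound in the variable $e_2$ controls that of $|\beta_2/p|^{\nu/2}$. Finally, $|e_1|^{-\nu}$ is integrable.
\end{proof}

From now on, probabilities refer to the standard Gaussian measure on symmetric matrices. It is invariant under orthogonal conjugation and equivalent to Lebesgue measure. For a complete flag $\mathcal F=(\Gamma_0\subset\dots\subset\Gamma_n)$, set
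$$
\Pi(Q,\mathcal F)=\prod_{j=1}^{n-1}\cG(\Gamma_j,\Gamma_{j+1}).
$$

\begin{cor}\label{flagmoment}
For every fixed flag and $1/2<\nu<1$, one has $\mathbb E\,\Pi(Q,\mathcal F)^{2\nu}\le C(n,\nu)$.
\end{cor}

\begin{proof}
By invariance, we may take $\mathcal F$ uniformly distributed and independent of $Q$. Given $Q,\Gamma_{j+1},\dots,\Gamma_n$, the space $\Gamma_j$ is a uniformly distributed hyperplane of $\Gamma_{j+1}$. Apply Lemma \ref{moment} successively for $j=1,\dots,n-1$.
\end{proof}

\subsection{Diophantine estimates}

For a proper $K$-subspace $\Gamma$ of dimension $m$, define
\begin{equation}\label{defP}
P(\Gamma)=\max\prod_{j=0}^{m-1}G(\Gamma_j,\Gamma_{j+1}),\qquad \widehat P(\Gamma)=P(\Gamma)\,G(\Gamma,\R^n).
\end{equation}
The maximum is over the chains of $K$-subspaces $\{0\}=\Gamma_0\subsetneq\dots\subsetneq\Gamma_m=\Gamma$.

\begin{prop}\label{dioph}
For almost every $Q$ and every rational $\kappa\in(0,1)$, there is $C$ with the following property. Let $K\ge1$, $L=K^\kappa$, and let $\Gamma$ be a proper $K$-subspace of dimension $m$. Then:
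\begin{enumerate}
\item[(D1)] $K^m\widehat P(\Gamma)\le C|\Gamma|K^NL$, and in particular $\widehat P(\Gamma)\le CK^NL$;
\item[(D2)] if $m=n-2$, then $K^{n-1}P(\Gamma)\le CK^NL$;
\item[(D3)] if $m=n-2$ and $\Gamma$ contains a non-zero integer vector of norm at most $L$, then $K^n\widehat P(\Gamma)\le CK^NL^{n/2+1}$;
\item[(D4)] if $1\le m\le n-2$, then $\|Q_\Gamma^{-1}\|\le CK^{n(n-2)}L$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat dyadic values of $K$.

\emph{Step 1.} Consider a fixed family of at most $S\le CK^{n^2}$ flags. By Corollary \ref{flagmoment}, the probability that $\Pi>S^{1/2}L$ for one of them is at most $CS^{1-\nu}L^{-2\nu}$. This is at most $C/L$ if $\nu$ is close to $1$. We shall use $O(\log 2K)$ families for each $K$. By the Borel--Cantelli lemma, almost surely $\Pi\le CS^{1/2}L$ on all of them.

By \eqref{coord} and Lemma \ref{explicit}, $\widehat P(\Gamma)\le C\,\Pi(Q,\mathcal F)$ for some $K$-flag $\mathcal F$ that passes through $\Gamma$ and is completed above $\Gamma$ by canonical basis vectors. It remains to count such flags.

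\emph{Step 2.} The hyperplane of such a flag has covolume at most $|\Gamma|$. A $K$-flag is determined by its hyperplane and by $n-2$ integer vectors of norm at most $K$ in that hyperplane. By \eqref{count}, the number of $K$-flags whose hyperplane has covolume at most $V$ is therefore bounded by
$$
C\sum_{v\in\Z^n,\ 0<|v|\le V}\big(K^{n-1}/|v|\big)^{n-2}\le CK^{(n-1)(n-2)}V^2 .
$$
Using these families for dyadic $V\le 2K^{n-1}$, we get $\widehat P(\Gamma)\le C|\Gamma|K^{N-(n-1)}L$. This proves (D1).

\emph{Step 3.} If $n=2$, (D2) is trivial and (D3) is empty. Let $n\ge3$ and $m=n-2$, and note that $n+n(n-3)/2=N$.

Since the gain increases with its second argument, $P(\Gamma)\le\widehat P(\Gamma')$ for some $K$-subspace $\Gamma'$ of dimension $n-3$. At most $CK^{n(n-3)}$ flags are attached to such subspaces. This proves (D2).

Suppose that $\Gamma$ contains an integer vector $k_0$ with $0<|k_0|\le L$. In any chain ending at $\Gamma$, the first member containing $k_0$ is obtained from the previous one by adding $k_0$. Hence there are at most $CL^nK^{n(n-3)}$ flags to consider. This proves (D3).

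\emph{Step 4.} The matrix $Q_\Gamma$ is the sum of its traceless part and of an independent Gaussian multiple of the identity. Thus $\|Q_\Gamma^{-1}\|\ge\lambda$ has probability at most $C/\lambda$. There are at most $CK^{n(n-2)}$ subspaces in (D4), and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Guided curves}\label{guided}

Let $w$ be a continuous curve in $\R^n$, defined on a compact interval, and let $K\ge1$, $\eta>0$. An integer vector $k$ is \emph{resonant at time $t$} if $0<|k|\le K$ and $|k\cdot w(t)|\le K\eta$. For a set of times $J$, let $\Lambda(J)$ be the span of the vectors that are resonant at some time of $J$. We write $J^\circ$ for the interior of $J$.

\begin{defn}\label{defguided}
Let numbers $g(\Gamma,\Lambda)\in[1,\infty]$ be given for all $K$-subspaces $\Gamma\subsetneq\Lambda$. The curve $w$ is \emph{$(K,\eta)$-guided with gains $g$} if the following holds. Whenever $J$ is a compact interval with $\Lambda(J^\circ)\subset\Gamma$, and $|\pi_\Gamma w|\le\delta$ on $J$ for some $\delta\ge\eta$, one has
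$$
\osc_J(\pi_\Lambda w)\le g(\Gamma,\Lambda)\,\delta .
$$
\end{defn}

In this section $w$ is guided, and $P,\widehat P$ are defined by \eqref{defP} with $g$ in place of $G$. For a proper $K$-subspace of dimension $m$, set
$$
\delta(\Gamma)=\eta\,(4K)^m\,P(\Gamma)/|\Gamma|\ \ge\ \eta .
$$
We say that $\Gamma$ \emph{carries} a compact interval $J$ if $\Lambda(J^\circ)\subset\Gamma$ and $|\pi_\Gamma w|\le\delta(\Gamma)$ on $J$. In that case
\begin{equation}\label{carry}
\osc_Jw\le g(\Gamma,\R^n)\,\delta(\Gamma)\le C\eta K^m\widehat P(\Gamma)/|\Gamma| .
\end{equation}
Each of the finitely many vectors $k$ is resonant on a closed set of times. This ensures that the shortest intervals chosen below exist.

\begin{lemma}\label{zone}
Let $J$ be a compact interval.
\begin{enumerate}
\item[(a)] If $\Gamma$ carries $J$, $\dim\Gamma\le n-2$, and $k\notin\Gamma$ is resonant at some time of $J$, then $\Gamma+\R k$ carries $J$.
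\item[(b)] Each of the spaces $\Lambda(J)$ and $\Lambda(J^\circ)$, if it is proper, carries $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Lambda=\Gamma+\R k$. On $J$ we have $|k\cdot w|\le K\eta+Kg(\Gamma,\Lambda)\delta(\Gamma)$. By \eqref{add},
$$
|\Lambda|\,|\pi_\Lambda w|\le4K\,g(\Gamma,\Lambda)\,|\Gamma|\,\delta(\Gamma)\le|\Lambda|\,\delta(\Lambda).
$$

(b) We use induction on the dimension of the space, the case of dimension zero being trivial. In a given dimension, the statement for $\Lambda(J^\circ)$ follows from that for $\Lambda(J)$, by exhausting $J^\circ$ with compact intervals and using continuity.

Let $\Lambda(J)\ne\{0\}$ be proper and fix $t\in J$. Choose a shortest compact interval $J'\subset J$ with $t\in J'$ and $\Lambda(J')=\Lambda(J)$. Then $\Lambda(J'^\circ)\ne\Lambda(J)$. This is clear if $J'=\{t\}$. Otherwise, equality would allow us to move inwards an endpoint different from $t$. By induction, $\Lambda(J'^\circ)$ carries $J'$. Adding the missing resonant vectors by (a), we find that $\Lambda(J)$ carries $J'$. This gives the required bound at time $t$.
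\end{proof}

\begin{lemma}\label{core}
Let $J$ be a compact interval with $\Lambda(J)=\R^n$. There are a compact interval $J'\subset J$ with $\Lambda(J')=\R^n$ and a $K$-subspace $\Gamma$ of dimension $n-2$ that carries $J'$. Moreover,
$$
|w|\le C\eta K^n\widehat P(\Gamma)\qquad\text{on }J' .
$$
\end{lemma}

\begin{proof}
Choose a shortest $J'=[t_1,t_2]$ with $\Lambda(J')=\R^n$. If $t_1<t_2$, the spaces $\Lambda([t_1,t_2))$ and $\Lambda((t_1,t_2])$ are proper and their sum is $\R^n$. Their intersection contains $\Lambda(J'^\circ)$, so $\dim\Lambda(J'^\circ)\le n-2$. This also holds if $t_1=t_2$. By Lemma \ref{zone}, we can enlarge $\Lambda(J'^\circ)$ to a space $\Gamma$ of dimension $n-2$ that carries $J'$.

Set $\tau=g(\Gamma,\R^n)\delta(\Gamma)$. Two vectors that are resonant somewhere in $J'$ complete $\Gamma$ to $\R^n$. By \eqref{carry}, both satisfy $|k\cdot w|\le2K\tau$ on all of $J'$. Applying \eqref{add} twice gives $|w|\le10K^2|\Gamma|\tau$.
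\end{proof}

The next result improves this bound near the resonances of low order.

\begin{prop}\label{web}
Let $Q$ satisfy Proposition \ref{dioph}, let $L=K^\kappa$, and suppose that $g=CG$. Let $J$ be a compact interval with $\Lambda(J)=\R^n$. Assume that for each $t\in J$ there is $k_0\in\Z^n$ with $0<|k_0|\le L$ and $|k_0\cdot w(t)|\le D$. Then
$$
\min_J|w|\le C\big(\eta K^NL^{n/2+1}+DK^{n-1}\big).
$$
\end{prop}

\begin{proof}
Take $J'$ and $\Gamma$ from Lemma \ref{core}. If $\Gamma$ contains a non-zero integer vector of norm at most $L$, the claim follows from (D3). Assume that it does not.

Call $k$ \emph{active at $t$} if it is resonant at $t$, or if $0<|k|\le L$ and $|k\cdot w(t)|\le D$. Let $\Lambda_t$ be the span of $\Gamma$ and of the vectors active at $t$. By hypothesis, $\dim\Lambda_t\ge n-1$.

Suppose that $\Lambda_t$ is a hyperplane for all $t\in J'$. Then, for a hyperplane $\Lambda\supset\Gamma$, we have $\Lambda_t=\Lambda$ exactly when some vector of $\Lambda\setminus\Gamma$ is active at $t$. This partitions $J'$ into finitely many closed sets, so $\Lambda_t$ is constant. It then contains $\Lambda(J')=\R^n$, which is absurd.

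Hence, at some $t\in J'$, we have $\R^n=\Gamma+\R k_0+\R k$, with $k_0$ as in the hypothesis and $k$ active. Applying \eqref{add} first to $k_0$ and then to $k$, we get
$$
|w(t)|\le CK|\Gamma|\big(D+L\delta(\Gamma)\big)\le C\big(DK^{n-1}+\eta LK^{n-1}P(\Gamma)\big).
$$
We conclude by (D2).
\end{proof}

\section{Proof of Theorem A}\label{pA}

\subsection{The frequency is a guided curve}

In view of Theorem C, we allow the perturbation to depend on additional canonical variables $z$, as in the Appendix.

\begin{lemma}\label{isguided}
Let $h$ be given by \eqref{quad} with $Q$ invertible. Let $K\ge\eps^{-c}$ and let $\eps$ be small. Consider a solution of $h(I)+f(I,\theta,z)$ on a time interval of length at most $e^{c_1K}$, with $c_1$ as in Corollary \ref{plane}. Assume that $|\omega(I(t))|\le C\eps^{-2}$, and that $f$ is holomorphic and bounded by $\eps$ on a neighborhood of fixed complex width of
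$$
\{\text{values of }I\}\times\T^n\times\{\text{values of }z\}.
$$
Then $t\mapsto\omega(I(t))$ is $(K,\eta)$-guided with gains $CG$, for some $\eta=C\sqrt\eps$.
\end{lemma}

\begin{proof}
Set $M=\max(1,\|Q\|)$, $r=\sqrt{\eps/c_0}$ and $\eta=2Mr$, with $c_0$ as in Lemma \ref{NF}. Let $J,\Gamma,\delta$ be as in Definition \ref{defguided}; we may assume that $J$ is not a point. By continuity, \eqref{nonres} holds on $A=I(J)$. Corollary \ref{plane} gives a curve $x$ parallel to $\Gamma$ with
$$
|x-I|\le r,\qquad |\pi_\Gamma\omega(x)|\le2\delta,\qquad \osc h(x)\le C\eps\le C\delta^2 .
$$
Apply Definition \ref{defgain} to $x+Q^{-1}\alpha$, with $C\delta$ in place of $\delta$.
\end{proof}

By Lemma \ref{zone}(b), \eqref{carry} and (D1), for $Q\in\cQ_n$ this curve satisfies
\begin{equation}\label{proper}
\Lambda(J)\ne\R^n\quad\Longrightarrow\quad\osc_J\omega\le C\sqrt\eps\,K^NL .
\end{equation}

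\subsection{Proof of the stability estimate}

\emph{Step 1. Parameters.} Choose $a'>a$ with $2Na'+2b<1$, and set
$$
K=\eps^{-a'},\qquad L=K^\kappa,\qquad D=\sqrt\eps\,K^{n(n-2)/4}L^2,\qquad R=\sqrt\eps\,K^NL^{n+2}.
$$
We take the rational $\kappa>0$ so small that $R=o(\eps^b)$. Since $N-\frac{n(n-2)}4-(n-1)=\frac{(n-2)^2}4$, we have
\begin{equation}\label{DK}
DK^{n-1}\le\sqrt\eps\,K^NL^2=o(R).
\end{equation}

Suppose that a solution stays in $\cB$ and drifts by $\eps^b$ within the time $\exp(\eps^{-a})$. As $a<a'$, this time is short enough for every use of Corollary \ref{plane} below. Since $Q$ is invertible, the frequency changes by more than $10R$. Its norm is thus at least $5R$ at one end of the time interval. Starting from that end, we find a compact interval $J$ such that
\begin{equation}\label{absurd}
\osc_J\omega=R,\qquad|\omega|\ge4R\ \text{ on }J .
\end{equation}
We show that this is impossible for small $\eps$.

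\emph{Step 2. Orbits close to the resonances of low order.} Suppose that for each $t\in J$ there is $k_0\in\Z^n$ with $0<|k_0|\le L$ and $|k_0\cdot\omega|\le D$. If $\Lambda(J)=\R^n$, then Proposition \ref{web} and \eqref{DK} give $\min_J|\omega|=o(R)$. Otherwise \eqref{proper} gives $\osc_J\omega=o(R)$. Both conclusions contradict \eqref{absurd}.

Therefore there is $t_*\in J$ at which the frequency $\omega_*$ satisfies $|k\cdot\omega_*|>D$ for all $0<|k|\le L$.

\emph{Step 3. A first averaging.} Let $\Sigma=\{\lambda\omega_*:\frac12\le\lambda\le2\}$, and consider the convex set
$$
A=\{I\in\cB:\ \dist(\omega(I),\Sigma)\le D/(4L)\}.
$$
On $A$ we have $|k\cdot\omega|\ge D/4$ for $0<|k|\le L$. Apply Lemma \ref{NF} with $\Gamma=\{0\}$, cut-off $L$ and radius $r_1=D/(8ML)$. This is allowed because $r_1\ge c\sqrt\eps L$ and $r_1\to0$. The Hamiltonian becomes $h_1+f_1$, where
$$
h_1=h+Z(I),\qquad|f_1|\le\eps_1:=C\eps e^{-cL}.
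$$
Note that $\eps_1$ is smaller than any power of $\eps$.

The function $Z$ differs from the average of $f$ by at most $C\eps^2/r_1^2$. On the $r_1/5$-neighborhood of $A$, Cauchy's estimates give
\begin{equation}\label{Z}
|Z|\le C\eps,\qquad|\nabla Z|\le\sqrt\eps,\qquad\|D^2Z\|\le C\Big(\eps+\frac{\eps^2}{r_1^4}\Big)=o\big(K^{-n(n-2)}L^{-1}\big).
\end{equation}
Let $J_1$ be the largest subinterval of $J$ that contains $t_*$ and on which $I(t)\in A$. It is compact. On $J_1$, let $\widetilde I$ be the new action and set $w=\nabla h_1(\widetilde I)$. Then
\begin{equation}\label{close}
|\widetilde I-I|\le\sqrt\eps,\qquad|w-\omega(I)|\le C\sqrt\eps .
\end{equation}

\emph{Step 4. A second averaging.} Let $\Gamma$ be a $K$-subspace with $\dim\Gamma\le n-2$. Let $x,x'$ be real points of the $r_1/5$-neighborhood of $A$, which is convex, with $x-x'\in\Gamma$. By (D4) and \eqref{Z},
$$
|x-x'|\le CK^{n(n-2)}L\,\big|\pi_\Gamma\big(\nabla h_1(x)-\nabla h_1(x')\big)\big| .
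$$
We repeat the proof of Lemma \ref{isguided} for $h_1+f_1$, with cut-off $K$ and radius $C\sqrt{\eps_1}=o(r_1)$, using this inequality in place of Definition \ref{defgain}. It shows that $w$ is $(K,\eta_1)$-guided with $\eta_1=C\sqrt{\eps_1}$, and with gains
$$
g(\Gamma,\cdot)=K^{n^2}\quad\text{if }\dim\Gamma\le n-2,\qquad g(\Gamma,\cdot)=\infty\quad\text{if }\dim\Gamma=n-1 .
$$
For this curve, all the finite bounds in \eqref{carry} and in Lemmas \ref{zone} and \ref{core} are at most $\eta_1K^C\le\eps$.

Let $\Lambda_1$ be the space $\Lambda(J_1)$ associated with $w$. Since $|w|\ge R$, Lemma \ref{core} shows that $\Lambda_1\ne\R^n$. Hence $\Lambda_1$ carries $J_1$.

\emph{Step 5. Conclusion.} If $\dim\Lambda_1\le n-2$, then \eqref{carry} and \eqref{close} give $\osc_{J_1}\omega\le C\sqrt\eps$.

If $\dim\Lambda_1=n-1$, then $|\pi_{\Lambda_1}w|\le\eps$ on $J_1$. Corollary \ref{plane}, applied to $h_1+f_1$, gives a curve $x$ parallel to $\Lambda_1$ with $|x-\widetilde I|\le\eps$ and $\osc h_1(x)\le\eps$. By \eqref{Z} and \eqref{close},
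$$
|\pi_{\Lambda_1}\omega(x)|\le C\sqrt\eps,\qquad\osc h(x)\le C\eps .
$$
Definition \ref{defgain} and (D1) now yield
$$
\osc_{J_1}\omega\le C\sqrt\eps\,G(\Lambda_1,\R^n)\le C\sqrt\eps\,K^NL .
$$
Moreover, $\omega(I(t))$ and $\omega_*$ both lie within $C\sqrt\eps$ of the line $\Lambda_1^\perp$, and $|\omega(I(t))-\omega_*|\le|\omega_*|/4$ by \eqref{absurd}.

In both cases $\osc_{J_1}\omega=o(R)$, and $\dist(\omega(I(t)),\Sigma)\le C\sqrt\eps<D/(4L)$ on $J_1$. By maximality $J_1=J$, and this contradicts \eqref{absurd}. Theorem A is proved. \qed

\section{Proof of Theorem B}\label{pB}

\subsection{Almost degenerate resonances}

We use the random Minkowski theorem of Athreya and Margulis \cite[Theorem 2.2]{AM1}: \emph{for $m\ge2$ and any measurable $X\subset\R^m$ of positive volume, the Haar probability that a unimodular lattice does not meet $X$ is at most $C_m/\operatorname{vol}X$.} They applied it to the small values of generic quadratic forms in \cite{AM2}, and Step 1 below follows their argument.

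\begin{prop}\label{null}
Almost every $Q$ has the following property. Let $E\subset\R^n$ be a rational subspace of dimension $m\ge2$, let $u_0\in E$ be a unit vector with $Qu_0\cdot u_0=0$, and let $\kappa>0$. For all large $K$ there are a $K$-subspace $\Gamma\subset E$ of dimension $m-1$ and a unit vector $u\in\Gamma$ such that
$$
|u-u_0|\le\kappa,\qquad|\pi_\Gamma Qu|\le K^{-m(m-1)+\kappa}.
$$
\end{prop}

\begin{proof}
There are countably many $E$, and the restriction of forms to $E$ is a surjective linear map. After choosing a basis of $E\cap\Z^n$, which changes norms by bounded factors, we may thus work in $E=\R^m$. Let $B$ be the inverse of the matrix of the restricted form. It suffices to consider almost every indefinite $B$. Fix a small rational $\sigma>0$.

\emph{Step 1.} Write $Bv\cdot v=\lambda B_0(\mathsf Av)$, where $\lambda>0$, $\mathsf A\in SL_m(\R)$, and $B_0$ is the standard form with the same signature. Let $\mathcal C$ be an open cone that contains a non-zero null vector of $B_0$. For large $Y$, the set
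$$
\{x\in\mathcal C:\ Y\le|x|\le2Y,\ |B_0(x)|\le Y^{2-m+\sigma}\}
$$
has volume at least $cY^\sigma$. By the random Minkowski theorem and the Borel--Cantelli lemma, for almost every $\mathsf A$ it meets $\mathsf A\Z^m$ for all large dyadic $Y$.

Let $\mathcal C$ run over a countable basis of cones, and note that $(\lambda,\mathsf A)\mapsto B$ is a surjective submersion onto the forms of the given signature. For almost every $B$, we obtain the following. In any prescribed open cone around the null vector $B^{-1}u_0$, and for all large dyadic $Y$, there is $\mathbf v\in\Z^m\setminus\{0\}$ such that
\begin{equation}\label{small}
|\mathbf v|\le CY,\qquad|Bv\cdot v|\le CY^{-m+\sigma},\qquad\text{where }v=\mathbf v/|\mathbf v| .
\end{equation}

\emph{Step 2.} We claim that $\Gamma=v^\perp$ is spanned by integer vectors of norm at most $CY^{\frac1{m-1}+3m\sigma}$. This is clear if $m=2$.

Let $m\ge3$ and $\ell=Y^{\frac1{m-1}-3\sigma}$. Consider the non-zero integer vectors of norm at most $Y^{1+\sigma}$ that are orthogonal to some primitive $k$ with $|k|\le\ell$. Since $k^\perp$ is a $|k|$-subspace, \eqref{count} bounds their number by
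$$
C\sum_{0<|k|\le\ell}Y^{(1+\sigma)(m-1)}/|k|\le CY^{m-2\sigma(m-1)} .
$$
For Gaussian $B$, the probability that one of their directions $v$ satisfies $|Bv\cdot v|\le Y^{-m+2\sigma}$ is at most $CY^{-2\sigma(m-2)}$. This is summable over dyadic $Y$.

Hence, for almost every $B$ and large $Y$, the vector in \eqref{small} is not among them. The lattice $\Gamma\cap\Z^m$ then has first minimum larger than $\ell$ and covolume at most $CY$. By Minkowski's second theorem, its last minimum is at most $CY/\ell^{m-2}$. This proves the claim.

\emph{Step 3.} The vector $u'=Bv-(Bv\cdot v)v$ belongs to $\Gamma$. Its direction $u$ is as close to $u_0$ as we wish, if the cone is narrow and $Y$ is large. Moreover $B^{-1}u'=v-(Bv\cdot v)B^{-1}v$, whose projection on $\Gamma$ is $O(Y^{-m+\sigma})$.

Given $K$, take the largest dyadic $Y$ for which the bound of Step 2, measured in the original norm, is at most $K$. The proposition follows if $\sigma$ is small enough in terms of $\kappa$.
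\end{proof}

Given such $\Gamma$ and $u$, set
\begin{equation}\label{corr}
y=\pi_\Gamma Qu,\qquad S=(y\cdot u)\,uu^{\mathsf T}-yu^{\mathsf T}-uy^{\mathsf T}.
\end{equation}
The matrix $S$ is symmetric, $\|S\|\le3|y|$ and $Su=-y$. Thus $(Q+S)u$ is orthogonal to $\Gamma$. Choose a basis $k_1,\dots,k_{m-1}$ of $\Gamma$ made of integer vectors of norm at most $K$, and write $u=\sum_jc_jk_j$. By Cramer's rule, $|c_j|\le K^n$.

\subsection{Construction of the drifting solution}

In case (i), take $E=\R^n$ and a unit null vector $u_0$ of $Q$ such that $\omega_*\in\R Qu_0$. In case (ii), move $I_*$ slightly so that $\omega_*$ has a rational direction. Then take $E=\omega_*^\perp$ and any unit null vector $u_0\in E$. Set $\rho_0=\frac12\dist(I_*,\partial\cB)$.

Choose $\frac1{m(m-1)}<a'<a$ and let $K=\eps^{-a'}$. Apply Proposition \ref{null} with $\kappa$ small, so that $|y|=o(\eps)$. In both cases $|\pi_\Gamma\omega_*|\le C(\kappa+|y|)$. For small $\kappa$ and $\eps$, the point $I_0=I_*-Q^{-1}\pi_\Gamma\omega_*$ therefore lies within $\rho_0/2$ of $I_*$. It satisfies $\pi_\Gamma\omega(I_0)=0$.

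With $\nu=e^{-2nK}$, define
$$
f(I,\theta)=\tfrac12S(I-I_0)\cdot(I-I_0)-\nu\sum_jc_j\sin(k_j\cdot\theta).
$$
Then $\|f\|\le C|y|+nK^ne^{-nK}\le\eps$. Consider the curve
$$
I(t)=I_0+\nu tu,\qquad\theta(t)=t\,\omega(I_0)+\tfrac12\nu t^2(Q+S)u .
$$
It satisfies $k_j\cdot\theta(t)=0$ for all $j$, so it solves Hamilton's equations for $h+f$. It stays in $\cB$ and covers the distance $\rho_0$ in the time $\rho_0e^{2nK}\le\exp(\eps^{-a})$. \qed

\section{Proof of Theorem C}\label{pC}

\subsection{Stability}

\emph{Step 1.} Replace $z$ by $\varrho z$ and $t$ by $\varrho^{-2}t$. The Hamiltonian becomes $h(I(z))+\widetilde F(z)$, where $h$ is given by \eqref{quad} with $\varrho^{-2}\alpha$ in place of $\alpha$. On the complex ball $|z|<10$, we have $|\widetilde F|\le\eps:=C\varrho^{d-4}$.

Choose $a'>a$ with $2Na'+2b<d-4$, and set $K=\varrho^{-a'}$, $L=K^\kappa$. We take $\kappa$ so small that $\sqrt\eps K^NL=o(\varrho^b)$. Consider a solution with $|z(0)|\le1$, on a compact interval $J\ni0$ of length at most $\exp(\varrho^{-a})$ on which $|z|\le2$.

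\emph{Step 2.} Action-angle variables are singular where some $I_j$ vanishes. We avoid them by the classical device of passing to rotating coordinates. Let $U_\theta$ be the time-one map of the Hamiltonian $\theta\cdot I(z)$, which is a product of plane rotations. Put
$$
I(t)=I(z(t)),\qquad\theta(t)=\int_0^t\omega(I(t'))\,dt',\qquad\zeta(t)=U_{-\theta(t)}z(t).
$$
Then $\dot\theta=\omega(I)$, and $\dot\zeta$ is the Hamiltonian vector field of $\widetilde F\circ U_\theta$. Also,
$$
\dot I_j=\{I_j,\widetilde F\}=-\partial_{\theta_j}\widetilde F(U_\theta\zeta).
$$
Thus $(I,\theta,\zeta)$ is a solution of the Hamiltonian $h(I)+\widetilde F(U_\theta\zeta)$ on $\R^n\times\T^n\times\R^{2n}$. Its perturbation is holomorphic and bounded by $\eps$ on a neighborhood of fixed width of $\R^n\times\T^n\times\{|\zeta|\le2\}$. Hence Lemma \ref{isguided} applies.

\emph{Step 3.} If $\Lambda(J)=\R^n$, then Lemma \ref{core} and (D1) give, at some time,
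$$
|\omega|\le C\sqrt\eps\,K^{n+N}L\le K^n=o(\varrho^{-2}),
$$
because $na'\le2Na'<2$. This is impossible, since $|\omega|\ge c\varrho^{-2}$. So \eqref{proper} applies, and $\osc_JI=o(\varrho^b)$. In particular $|z|$ does not reach $2$, and the estimate extends to the whole time interval. Returning to the original variables proves (i).

\subsection{Optimality}

Choose $\frac2{n(n-1)}<a'<a$ and let $K=\lceil\varrho^{-a'}\rceil$. Apply Proposition \ref{null} with $E=\R^n$ and $\kappa$ small. We obtain $\Gamma,u$, and $S,k_j,c_j$ as in \eqref{corr} and below it, with $\|S\|=o(\varrho^2)$.

Let $v$ be a unit normal to $\Gamma$. Some vertex $I_0$ of the cube $[\varrho^2/(8n),\varrho^2/(4n)]^n$ satisfies $|v\cdot I_0|\ge\varrho^2/(16n)$. Define
$$
\alpha=\lambda v-\pi_\Gamma(Q+S)I_0,
$$
with $\lambda$ chosen so that $|\alpha|=1$. In the polar action-angle variables of $z$, let $F=F_1+F_2$, where
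$$
F_1=\frac{v\cdot I}{2\,v\cdot I_0}\,SI\cdot I,\qquad
F_2=-\frac\nu2(I_1\cdots I_n)^K\sum_jc_j\sin(2k_j\cdot\theta),\qquad\nu=\frac1{2nK^n}.
$$
The function $F_1$ is a homogeneous polynomial of degree six in $z$, with coefficients $o(1)$. Each function $(I_1\cdots I_n)^Ke^{\pm2ik_j\cdot\theta}$ is a monomial of degree $2nK$ in the variables $(x_l\pm iy_l)/\sqrt2$. Hence $F$ is a polynomial, and $|F|\le|z|^6$ on the complex unit ball.

On the line $I_0+\R u$ we have $v\cdot I=v\cdot I_0$. The projection on $\Gamma$ of the gradient of $\alpha\cdot I+\frac12QI\cdot I+F_1$ is there equal to $\pi_\Gamma(Q+S)(I-I_0)=0$. Also, $\partial_IF_2=0$ where all the $k_j\cdot\theta$ vanish. The solution starting at $(I_0,0)$ thus satisfies
$$
k_j\cdot\theta=0,\qquad\dot I=\nu\,(I_1\cdots I_n)^Ku .
$$
It has $|z(0)|\le\varrho$. Until it has covered the distance $\varrho^2/(16n)$, all its actions are at least $\varrho^2/(16n)$. It therefore covers this distance in a time at most $\exp(CK\log(1/\varrho))\le\exp(\varrho^{-a})$. \qed

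\appendix

\section{The resonant normal form}

The following lemma is a variant of P\"oschel's normal form \cite{P}. We include a proof because we need additional variables and a second order estimate.

Let $A\subset\R^n$, $W\subset\R^{2n'}$ with $n'\ge0$, and $r,\sigma\in(0,1]$. For $\tau\in(0,1]$, let $\mathcal U_\tau$ be the set of complex points $(I,\theta,z)$ such that
$$
\dist(I,A)<\tau r,\qquad\max_j|\operatorname{Im}\theta_j|<\tau\sigma,\qquad\dist(z,W)<\tau\sigma .
$$
For a subspace $\Gamma$, let $f_\Gamma$ be the sum of the Fourier modes of $f$ with $k\in\Gamma$. In this appendix, constants depend only on $n,n',\sigma$ and $M$.

\begin{lemma}\label{NF}
There is $c_0>0$ with the following property. Let $h(I)$ and $f(I,\theta,z)$ be holomorphic on $\mathcal U_1$ and real on real points, with $\|D^2h\|\le M$, $M\ge1$, and $|f|\le\eps\le c_0r^2$. Let $K\ge1$ and assume that
\begin{equation}\label{nonres}
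|k\cdot\nabla h(I)|\ge2MKr\qquad\text{for }I\in A,\quad k\in\Z^n\setminus\Gamma,\quad|k|\le K .
\end{equation}
Then there is a real symplectic embedding $\Phi:\mathcal U_{1/4}\to\mathcal U_1$ such that $(h+f)\circ\Phi=h+Z+f_*$, with
$$
Z=Z_\Gamma,\qquad|Z-f_\Gamma|\le C\eps^2/r^2,\qquad|f_*|\le C\eps e^{-cK}.
$$
The map $\Phi$ moves the actions by at most $C\eps/r$. Every point of $A\times\T^n\times W$ is the image of a real point of $\mathcal U_{1/8}$.
\end{lemma}

\begin{proof}
With suprema taken over $\mathcal U_\tau$, set
$$
[u]_\tau=\sum_ke^{\tau\sigma|k|_1}\big((1+|k|_1)\sup|u_k|+r\sup|\partial_Iu_k|+\sup|\partial_zu_k|\big).
$$
Cauchy's estimates give $[f]_{3/4}\le C\eps$. The weighted Fourier norm of a bracket $\{u,\chi\}$ is at most $C[u]_\tau[\chi]_\tau/r$. One more Cauchy estimate gives
\begin{equation}\label{bracket}
[\{u,\chi\}]_{\tau-\tau'}\le\frac C{r\tau'}\,[u]_\tau[\chi]_\tau .
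\end{equation}

We make $j_*=\lceil K\rceil$ steps, with $\tau_j=\frac34-\frac j{4j_*}$. At step $j$ the Hamiltonian is $h+Z_j+f_j$, and we write $\epsilon_j=[f_j]_{\tau_j}$. Initially $Z_0=0$ and $f_0=f$.

Let $f_j'$ be the sum of the modes of $f_j$ with $k\notin\Gamma$ and $|k|\le K$. For these modes, $|k\cdot\nabla h|\ge MKr$ on $\mathcal U_1$. Hence $\{h,\chi_j\}=-f_j'$ has a solution with $[\chi_j]_{\tau_j}\le2\epsilon_j/(Kr)$. Write $\operatorname{ad}=\{\cdot,\chi_j\}$. The time-one map of $\chi_j$ leads to
$$
Z_{j+1}=Z_j+f_j-f_j',\qquad f_{j+1}=\sum_{l\ge1}\frac{\operatorname{ad}^l}{l!}\Big(Z_j+f_j-\frac{f_j'}{l+1}\Big).
$$
Divide $\tau_j-\tau_{j+1}$ into $l$ equal parts, and use \eqref{bracket} and $l^l\le e^ll!$. This gives
$$
[\operatorname{ad}^lu/l!]_{\tau_{j+1}}\le(C\epsilon_j/r^2)^l\,[u]_{\tau_j}.
$$
If $c_0$ is small, it follows by induction that $[Z_j]_{\tau_j}\le2\epsilon_0$ and $\epsilon_{j+1}\le C\eps r^{-2}\epsilon_j\le\epsilon_j/2$.

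In the units $(r,\sigma,\sigma)$, the flow of $\chi_j$ moves points by at most $C\epsilon_j/(Kr^2)\le Cc_02^{-j}/K$ during a unit of time. So it maps $\mathcal U_{\tau_{j+1}}$ into $\mathcal U_{\tau_j}$. Let $\Phi$ be the composition of these maps. The same bound for the inverse flows gives the stated properties of $\Phi$.

Finally, set $Z=(Z_{j_*})_\Gamma$. Then $|Z-f_\Gamma|\le\sum_{j\ge1}\epsilon_j\le C\eps^2/r^2$. The function $Z_{j_*}-Z$ contains only modes with $|k|>K$, so it is bounded by $C\eps e^{-\sigma K/4}$ on $\mathcal U_{1/4}$. Together with $f_{j_*}$, it forms $f_*$.
\end{proof}

\begin{cor}\label{plane}
There is $c_1>0$ with the following property. Under the hypotheses of Lemma \ref{NF}, consider a solution of $h+f$ that stays in $A\times\T^n\times W$ for a time at most $e^{c_1K}$. Then there is a continuous curve $x$, contained in an affine subspace parallel to $\Gamma$, such that
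$$
|x(t)-I(t)|\le r/2,\qquad\osc h(x)\le C\eps\Big(1+e^{-c_1K}\sup_{\mathcal U_1}|\nabla h|\Big).
$$
\end{cor}

\begin{proof}
Let $\widetilde I$ be the action in the new variables, and let $c_1=c/2$, with $c$ as in Lemma \ref{NF}. By conservation of energy, $\osc h(\widetilde I)\le C\eps$. Since $\partial_\theta Z\in\Gamma$, the component of $\widetilde I$ orthogonal to $\Gamma$ moves at speed at most $C\eps e^{-2c_1K}$.

Let $x$ be the orthogonal projection of $\widetilde I$ onto $\widetilde I(t_0)+\Gamma$, where $t_0$ is the initial time. Then $|x-\widetilde I|\le C\eps e^{-c_1K}$. Both estimates follow, after reducing $c_0$ if necessary.
\end{proof}

\end{document}
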